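# The Galois group of a random polynomial with bounded coefficients is the symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a random polynomial of degree $n$ with independent, bounded, non-degenerate integer coefficients and $f(0)\neq0$. We prove that its Galois group is $S_n$ with probability $1-O(1/\log n)$. This includes coefficients $\pm1$ and coefficients $0,1$. We also prove that the non-cyclotomic part of $f$ is irreducible with probability at least $1-\exp(-n/(\log n)^{O(1)})$. Neither statement was known in this generality, even under the generalized Riemann hypothesis. The proofs use no information about zeta functions. The main idea is that separation of the complex roots forces irreducibility.

## 1. Introduction

Fix an integer $H\ge1$ and $\eta\in(0,1)$. Throughout, $f(x)=\sum_{i=0}^n a_ix^i$ has independent integer coefficients satisfying
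$$|a_i|\le H,\qquad a_0a_n\ne0,\qquad \max_b\mathbb P(a_i=b)\le1-\eta\quad(0<i<n).$$
This covers random Littlewood polynomials and random $0,1$ polynomials. More generally, it covers every finitely supported law on $\mathbb Z$ other than a point mass, for monic or non-monic polynomials, conditioned on $a_0a_n\neq0$. The coefficients need not be identically distributed. Constants depend only on $H$ and $\eta$, and $n$ is large.

**Theorem 1.** With probability $1-O(1/\log n)$, the polynomial $f$ is irreducible over $\mathbb Q$ and has Galois group $S_n$.

**Theorem 2.** With probability at least $1-\exp(-n/(\log n)^{320})$, the polynomial $f$ is a product of cyclotomic polynomials and one non-cyclotomic polynomial that is irreducible over $\mathbb Q$. On this event every multiple root of $f$ is a root of unity. Moreover,
$$\mathbb P(f\text{ is reducible})=\mathbb P\big(f(1)f(-1)=0\big)+O(1/n)=O(n^{-1/2}).$$

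**Theorem 3.** With probability $1-O(1/\log n)$, some prime divides $\operatorname{disc}f$ exactly once and the Galois group of $f$ contains a transposition.

### Previous results

*Multiple roots.* Peled, Sen and Zeitouni [PSZ] and Feldheim and Sen [FS] estimated the probability of a double root, under restrictions on the largest atom. Michelen and Yakir [MY] found the limit law for root separation. They deduced that double roots have probability $o(1)$ for a wide class of laws.

*Irreducibility.* Odlyzko and Poonen [OP] conjectured that almost all $0,1$ polynomials are irreducible. Konyagin [Kon] excluded factors of degree at most $cn/\log n$. Bary-Soroker and Kozma [BK], and Bary-Soroker, Koukoulopoulos and Kozma [BKK], proved irreducibility and containment of $A_n$ for certain laws, such as the uniform law on at least 35 consecutive integers. Littlewood polynomials of special degrees were treated in [BHKP].

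Under the Riemann hypothesis for Dedekind zeta functions, Breuillard and Varjú [BV] treated general i.i.d. coefficients. They proved that the non-cyclotomic part is irreducible with failure probability $\exp(-c\sqrt n/\log n)$, and that its Galois group contains the alternating group with high probability. Kogler [Kog] proved the Odlyzko–Poonen conjecture unconditionally, with failure probability $\exp(-cn/(\log n)^4)$ for the non-cyclotomic part. His theorem is specific to uniform $0,1$ coefficients.

Recent preprints [CT, Liu], building on work of OpenAI, give zero-free half-planes for all Dedekind zeta functions. These supply the hypothesis of [BV, Theorem 5]. We therefore do not claim qualitative irreducibility for i.i.d. coefficients as a new statement, although our proof is independent of those works.

*$A_n$ versus $S_n$.* The method of [BV] cannot distinguish these two groups, and the question is raised there. Bary-Soroker and Goldgraber [BG] obtained $S_n$ when the range of the coefficients grows. Blachar, Breuillard and Kozma [BBK] proved that the discriminant is a square with probability $O(1/\log n)$ when the coefficient law has Rényi entropy $H_2>12$. This requires more than $160{,}000$ coefficient values.

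### What is new

Theorems 1 and 3 remove the entropy assumption and determine the typical Galois group for every bounded law. Theorem 2 improves the conditional exponent $n^{1/2-o(1)}$ of [BV] to $n^{1-o(1)}$, unconditionally, for every bounded law. This is optimal up to the logarithmic factor. As observed in [BV], a bound $e^{-cn}$ would imply Lehmer's conjecture. We do not expect the rate $1/\log n$ in Theorem 1 to be sharp.

### Method

Reveal the first three quarters of the coefficients. If the roots of $f$ well inside the unit disc are mostly stable, the revealed coefficients locate them very accurately. The other roots contribute little to the sums $\sum\alpha^{-k}$ over the roots of a divisor. By Newton's identities, it suffices to know the $k$-th sum to within about $k$. This leaves only $e^{o(d)}$ candidates for a divisor of large degree $d$. The unrevealed coefficients rule out each candidate with probability $1-e^{-cd}$. The same count excludes subfields of small degree.

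Counting polynomials through power sums goes back to [DK, Kon]. Our stability estimate develops the argument of [MY, §2], which detects a double zero through a critical point of a truncation. For Theorem 3 we look, as in [BBK], for a prime dividing the discriminant exactly once. The obstacle there is repeated factors of large degree modulo $p$, which we remove by Poonen's decoupling trick [Poo]. For squarefree polynomials with restricted coefficients over a finite field, see also [Baz].

## 2. Notation and standard facts

Roots are counted with multiplicity, and $M(\cdot)$ is the Mahler measure. Put
$$L=\log n,\qquad \Gamma=L^A,\qquad \Lambda=\Gamma^4,\qquad \delta=\Gamma^{-12},\qquad \lambda(z)=\log(1/|z|).$$
Sections 4 and 5 hold for any fixed $A\ge6$. We use $A=6$ in Section 6 and $A=30$ in Section 8. Let $m=\lceil3n/4\rceil$ and write $f=P+x^mQ$ with $\deg P<m$. We call $P$ the *prefix*.

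**(F1)** We have $M(f)\le H\sqrt{n+1}$, and every root satisfies $|\alpha|\ge1/(H+1)$.

**(F2)** For $z,w$ in the unit disc let $G(z,w)=\log\frac{|1-\bar wz|}{|z-w|}\ge0$. Dividing $f$ by its Blaschke factors and applying the maximum principle gives
$$\sum_{f(\alpha)=0,\ |\alpha|<1}G(z,\alpha)\le\log\frac{H(n+1)}{|f(z)|}.$$
At $z=0$ this gives $\sum_{|\alpha|<1}\lambda(\alpha)\ll L$.

**(F3)** A polynomial $g$ of degree at most $n$ with $g'(z)\ne0$ has a root within $n|g(z)/g'(z)|$ of $z$.

**(F4)** For $0<j<n$ there is an integer $1\le h_j\le2H$ with
$$|\mathbb Ee^{ita_j}|\le\exp\big(-c\|h_jt/2\pi\|_{\mathbb R/\mathbb Z}^2\big).$$
Indeed, if $a_j'$ is an independent copy, then $|a_j-a_j'|$ takes some nonzero value with probability at least $\eta/2H$.

**(F5)** Let $g$ have degree $d$ and $g(0)\ne0$. Condition on all coefficients except $t\le d$ consecutive ones with indices in $[1,n-1]$. At most one assignment of these gives $g\mid f$, so this event has conditional probability at most $(1-\eta)^t$.

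**(F6)** For a submultiset $\Omega$ of the roots, put
$$s_k(\Omega)=\sum_{\alpha\in\Omega}\alpha^{-k},\qquad g_\Omega(x)=\prod_{\alpha\in\Omega}(1-x/\alpha)=\exp\Big(-\sum_{k\ge1}s_k(\Omega)x^k/k\Big).$$
By Gauss's lemma, the coefficients of $a_0g_\Omega$ are algebraic integers. If $g_\Omega$ and $g_{\Omega'}$ agree below degree $k$, their coefficients of $x^k$ differ by $-(s_k(\Omega)-s_k(\Omega'))/k$.

## 3. Two anticoncentration inequalities

The first inequality says that $f$ is unlikely to be nearly divisible by a given Blaschke product. It was suggested by the relation between entropy and Mahler measure in [BV2].

**Lemma 4.** Let $S$ be a set of $k\le n$ points with $0<|w|\le1-1/n$. Put
$$B(z)=\prod_{w\in S}\frac{z-w}{1-\bar wz},\qquad W=\min\Big(1,\sum_{w\in S}\lambda(w)\Big).$$
Let $\sigma,t\ge1$ be integers with $\sigma+t\le n$. Conditionally on $a_0,\dots,a_{\sigma-1}$, the probability that
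$$|f(w)|\le n^{-3}|w|^{\sigma+t}|B'(w)|\quad\text{for all }w\in S\tag{1}$$
is at most $2^{k+1}e^{-cWt}$.

*Proof.* Put $\xi_i=a_{\sigma+i}-\mathbb Ea_{\sigma+i}$ and write
$$f=f_0+z^\sigma h+z^{\sigma+t}g,\qquad h=\sum_{0\le i<t}\xi_iz^i,\qquad g=\sum_{i\ge0}\xi_{t+i}z^i.$$
After conditioning, $f_0$ is deterministic. Norms below are in $L^2$ of the unit circle.

Choose a deterministic $y\in\operatorname{span}(z^{-1},\dots,z^{-k})$ that agrees with $z^{-\sigma}f_0$ on $S$. Let $\Pi$ be the orthogonal projection onto the span of the kernels $1/(1-\bar wz)$, $w\in S$. Then $\Pi g=g$ on $S$. Define
$$E(z)=\sum_{w\in S}\frac{f(w)}{w^{\sigma+t}B'(w)}\,\frac{B(z)}{z-w}.$$
This function agrees with $z^{-\sigma-t}f$ on $S$, and (1) implies $\|E\|\le1$.

The function $V=y+h+z^t(\Pi g-E)$ vanishes on $S$. So $U=V/B=\sum U_iz^i$ is holomorphic on the closed disc, apart from a possible pole at $0$. Since $|B|=1$ on the circle,
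$$\|U\|^2=\|y\|^2+\|h\|^2+\|\Pi g-E\|^2.$$
Let $U_-$ be the principal part of $U$. Then $y$ is the principal part of $BU_-$, so $\|y\|\le\|U_-\|$. Thus (1) implies
$$\sum_{0\le i<t}(|U_i|^2-\xi_i^2)\le2\|\Pi g\|^2+2.\tag{2}$$

For $0\le i<t$, the number $U_i$ is also the $i$-th Laurent coefficient of $(y+h)/B$ at $0$. Hence $\operatorname{Re}(B(0)U_i)=\xi_i+\gamma_i$, where $\gamma_i$ depends only on $\xi_0,\dots,\xi_{i-1}$. Since $|B(0)|^{-2}\ge1+W$,
$$|U_i|^2-\xi_i^2\ \ge\ X_i:=W\xi_i^2+(1+W)(2\xi_i\gamma_i+\gamma_i^2).$$
Hoeffding's lemma gives $\mathbb Ee^{s\xi_i}\le e^{s^2H^2/2}$. Consequently $\mathbb Ee^{-v(2\xi_i\gamma+\gamma^2)}\le1$ for all real $\gamma$ and $0\le v\le1/(2H^2)$. Also $|\xi_i|\le 2H$ and $\mathbb E\xi_i^2\ge\eta/2$. With $u=1/(8H^2)$, Cauchy–Schwarz therefore gives
$$\mathbb E(e^{-uX_i}\mid\xi_0,\dots,\xi_{i-1})\le e^{-cW}.$$

Let $Z$ be a standard Gaussian vector in the range of $\Pi$, viewed as a real space of dimension $2k$. Hoeffding's lemma also gives
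$$\mathbb Ee^{2u\|\Pi g\|^2}=\mathbb Ee^{2\sqrt u\operatorname{Re}\langle Z,g\rangle}\le\mathbb Ee^{2uH^2\|Z\|^2}=2^k.$$
As $g$ is independent of the $X_i$, Markov's inequality bounds the probability of $\sum X_i\le2\|\Pi g\|^2+2$ by $e^{2u}2^ke^{-cWt}$. By (2), this proves the lemma. ∎

The second inequality is a standard small-ball estimate; compare [RV].

**Lemma 5.** Let $v_i\in\mathbb R^N$, indexed by a subset of $[1,n-1]$, satisfy $\sum v_iv_i^{\mathsf T}=I$ and $0<|v_i|\le x$. Then, for every $y$,
$$\mathbb P\Big(\Big|\sum a_iv_i-y\Big|\le x\sqrt N\Big)\le(Cx)^N.$$

*Proof.* Let $\phi_i$ be the characteristic function of $a_i$. Put $c_i=|v_i|^2$, $e_i=v_i/|v_i|$, and $\psi_i(t)=|\phi_i(|v_i|t)|^{1/c_i}e^{-x^2t^2/2}$. By Fourier inversion, the probability is at most
$$e^{N/2}\,\mathbb Ee^{-|\sum a_iv_i-y|^2/2x^2}\le(Cx)^N\int_{\mathbb R^N}\prod_i\psi_i(\langle\xi,e_i\rangle)^{c_i}\,d\xi.$$
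Since $\sum c_ie_ie_i^{\mathsf T}=I$, the geometric Brascamp–Lieb inequality [Bal] bounds the integral by $\prod(\int\psi_i)^{c_i}$. By (F4), the first factor of $\psi_i$ is bounded by a function of period $2\pi/(h_i|v_i|)\gg1/x$ whose integral over a period is $O(1)$. So $\int\psi_i\ll1$. Finally, $\sum c_i=N$. ∎

## 4. Stability of the roots

### Deep roots

Call a root $\alpha$ *deep* if $\lambda(\alpha)\ge\Lambda/n$. A deep root is *unstable* if $|f'(\alpha)|<|\alpha|^{n/5}$, and *stable* otherwise.

**Proposition 6.** With probability at least $1-\exp(-n/\Gamma^7)$,
$$\sum_{\alpha\text{ unstable}}\lambda(\alpha)\le\Gamma^{-2}.\tag{R1}$$

*Proof.* Suppose (R1) fails. We construct a set $S$ that satisfies (1) and belongs to a short list.

For one of $O(L)$ dyadic values $\lambda\in[\Lambda/n,\log(H+1)]$, there are $\gg1/(\lambda\Gamma^2L)$ unstable roots with $\lambda\le\lambda(\alpha)<2\lambda$. Set
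$$\tau=\lfloor n/\Gamma\rfloor,\qquad J=\lfloor\Gamma/100\rfloor,\qquad\rho=e^{-10\lambda\tau}.$$
Then $\log(1/\rho)\ge9\Gamma^3$, so $n^{O(J^2)}=\rho^{-o(1)}$. Also $\rho^J\ge e^{-\lambda n/10}$ and $\rho^{J-1}\le e^{-\lambda n/11}$.

**Step 1: a witness near each root.** For one of these roots $\alpha$, put
$$c_j=f^{(j)}(\alpha)/j!,\qquad\kappa=\max_{1\le j<J}|c_j|\rho^j.$$
We have $|c_j|\le Hn^{j+1}$ and $|c_1|<\rho^J$. Taylor expansion gives
$$|f(w)|\le\rho^{-o(1)}\max(\kappa,\rho^J)\qquad\text{if }|w-\alpha|\le n^{O(J)}\rho.\tag{3}$$
Such points $w$ satisfy $|w|^n\asymp|\alpha|^n$ and $\lambda/2\le\lambda(w)\le3\lambda$. We choose such a point $w_\alpha$, and integers $\sigma,t$ with $\sigma+2t\le n$, so that
$$|f(w_\alpha)|\le|w_\alpha|^{\sigma+2t}.\tag{4}$$

*Type A: $\kappa\le\rho^J$.* Choose $w_\alpha\in\rho\mathbb Z[i]$ within $n\rho$ of $\alpha$. There are enough lattice points to make all these choices distinct. By (3), $|f(w_\alpha)|\le e^{-\lambda n/11}$. So (4) holds with $\sigma=1$ and $t=\lfloor n/100\rfloor$.

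*Type B: $\kappa>\rho^J$.* The maximum defining $\kappa$ is attained at some $j\ge2$, and $|c_{j-1}|\le|c_j|\rho$. Since $|\alpha|^{n/10}<|c_j|\rho<1$, there is a positive multiple $\sigma\le n/10+\tau$ of $\tau$ with
$$|\alpha|^\sigma\le|c_j|\rho<|\alpha|^{\sigma-\tau}.$$
Let $f_\sigma=\sum_{i<\sigma}a_iz^i$. Its Taylor coefficients at $\alpha$ of order at most $J$ differ from those of $f$ by at most $n^{O(J)}|c_j|\rho$. By (F3), $f_\sigma^{(j-1)}$ has a root $w_\alpha$ within $n^{O(J)}\rho$ of $\alpha$. Using (3) and $\rho\le|\alpha|^{5\tau}$, we get
$$|f(w_\alpha)|\le|c_j|\rho^{2-o(1)}\le|\alpha|^{\sigma+3\tau}.$$
So (4) holds with $t=\tau$. The point $w_\alpha$ is a root of a nonzero derivative of $f_\sigma$. It therefore lies in a set of at most $n^2$ points determined by $a_0,\dots,a_{\sigma-1}$.

**Step 2: separated witnesses.** If $\alpha$ has type B, Cauchy's inequality gives a point $z$ with $|z-\alpha|=\rho$ and $|f(z)|>\rho^J$. Each root within $\sqrt\rho$ of $\alpha$ contributes at least $\frac13\log(1/\rho)$ to the sum in (F2). So there are at most $4J$ such roots.

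Keep the more numerous type. If it is type B, pass to a $\sqrt\rho$-separated subfamily, and then to the most frequent of the at most $\Gamma$ values of $\sigma$. In either case we obtain $N\gg1/(\lambda\Gamma^4L)$ witnesses with common $\sigma,t$ and mutual distances at least $\rho$.

Distinct witnesses $w$ and $w'=w_{\alpha'}$ satisfy
$$G(w,w')\le3G(w,\alpha')+1/n.$$
Indeed, if $|w-\alpha'|\ge\sqrt\rho$, the two values of $G$ differ by at most $\rho^{1/2-o(1)}$. Otherwise $G(w,\alpha')\ge\frac12\log(1/\rho)-O(L)$, while $G(w,w')\le\log(2/\rho)$. By (F2),
$$\Theta(w):=\sum_{w'\ne w}G(w,w')\le3\log\frac{H(n+1)}{|f(w)|}+1.$$

**Step 3: thinning.** Select each witness independently with probability $\theta=t/(20n)$. Discard a selected $w$ if the sum of $G(w,w')$ over the other selected points exceeds $2\theta\Theta(w)$. By Markov's inequality, the expected number left is at least $\theta N/2$. Fix an outcome $S$ with $k=|S|\ge\theta N/2$.

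The Blaschke product of $S$ satisfies $|B'(w)|\ge e^{-2\theta\Theta(w)}$ on $S$. By (4),
$$\frac{|f(w)|}{|B'(w)|}\le n|f(w)|^{1-6\theta}\le n|w|^{\sigma+1.7t}\le n^{-3}|w|^{\sigma+t}.$$
Thus (1) holds. Moreover $1/(\Gamma^5L)\ll k\lambda\ll L$, where the upper bound comes from (F2).

**Step 4: union bound.** Fix the type and $\lambda,\sigma,k$, and condition on $a_0,\dots,a_{\sigma-1}$. Every possible $S$ has $W\ge\min(1,k\lambda/2)\gg k\lambda/L$. By Lemma 4, it satisfies (1) with probability at most $2^{k+1}\exp(-ck\lambda t/L)$.

For type A there are at most $(C\rho^{-2})^k=\exp(O(k\lambda n/\Gamma))$ possible sets, and $t\asymp n$. For type B there are at most $n^{2k}$ possible sets, and $\lambda t\gg\Gamma^3$. In both cases the total probability is at most
$$\exp(-c'k\lambda\tau/L)\le\exp\big(-c''n/(\Gamma^6L^2)\big).$$
Summing over the $n^{O(1)}$ choices of parameters completes the proof. ∎

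### Roots closer to the circle

A *scale* is a power of two $D\in[n/\Lambda,10n/L]$. There are $O(\log L)$ scales. For $\nu\in\mathbb Z/D\mathbb Z$ put
$$z_\nu(u)=e^{(2\pi i\nu-u)/D},\qquad F_\nu(u)=D^{-1/2}f(z_\nu(u)),\qquad Q_\nu(u)=D^{-1/2}Q(z_\nu(u)).$$
Let $\mathcal R=[1,2]+i[-\pi,\pi]$ and $\mathcal R'=[\frac12,3]+i[-4,4]$. The *cells* $z_\nu(\mathcal R)$ cover the annulus $1/D\le\lambda(z)\le2/D$.

Fix a $\delta$-net of $\mathcal R$ that contains $1$ and has $O(\delta^{-2})$ points. A cell is *small* if $|F_\nu|\le\delta^{5/3}$ at some net point.

**Proposition 7.** With probability at least $1-\exp(-cn/\Gamma^{52})$,
$$\text{each scale }D\text{ has at most }\delta^{1/2}D\text{ small cells}.\tag{R2}$$

*Proof.* Fix $D$ and let $N=\lfloor\delta^4D\rfloor\gg n/\Gamma^{52}$. Call $(\nu_1,\dots,\nu_N)$ *spread* if the $2N$ residues $\pm\nu_l$ have mutual distances at least $L^2$ in $\mathbb Z/D\mathbb Z$. Fix a spread tuple and net points $u_l$, and put $w_l=z_{\nu_l}(u_l)$.

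Consider the Gram matrix $D^{-1}\sum_{j=1}^D(\zeta\overline{\zeta'})^j$, indexed by $\zeta,\zeta'\in\{w_l,\bar w_l:l\le N\}$. Its diagonal entries lie in $[e^{-4},1]$. An off-diagonal entry is $O(1/s)$ if the corresponding residues have distance $s$. The off-diagonal row sums are therefore $O(1/L)$, and all eigenvalues are $\asymp1$.

It follows that the vectors $v_j=D^{-1/2}(\operatorname{Re}w_l^j,\operatorname{Im}w_l^j)_{l\le N}$ satisfy $cI\le\sum_{j=1}^Dv_jv_j^{\mathsf T}\le CI$ and $|v_j|\le\delta^2$. Condition on the coefficients other than $a_1,\dots,a_D$, normalize these vectors, and apply Lemma 5 with $x=C\delta^{5/3}$. This gives
$$\mathbb P\big(|F_{\nu_l}(u_l)|\le\delta^{5/3}\text{ for all }l\big)\le(C\delta^{10/3})^N.$$
So the expected number of spread tuples of small cells is at most $(C\delta^{4/3}D)^N$.

If there are more than $\delta^{1/2}D$ small cells, there are at least $(\delta^{1/2}D/2)^N$ such tuples. This is because each successive choice must avoid only $O(NL^2)$ residues. By Markov's inequality, this has probability at most $e^{-N}$. Now sum over the scales. ∎

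Call an integer polynomial of degree $n$, with height at most $H$ and nonzero constant term, *regular* if it satisfies (R1) and (R2). We have proved
$$\mathbb P(f\text{ is not regular})\le\exp(-n/\Gamma^{53}).\tag{5}$$

A cell is *good* if it is not small and $|F_\nu|,|Q_\nu|\le\delta^{-1/4}$ on $\mathcal R'$. Otherwise it is *bad*.

**Lemma 8.** Let $f$ be regular and let $D$ be a scale.

1. A good cell contains $O(\log L)$ roots, and $|F_\nu'|\ge\delta$ at each of them.
2. The bad cells contain $O(n/\Gamma^6)$ roots in total.

*Proof.* (1) Suppose that $|F_\nu'|<\delta$ at a zero in $\mathcal R$. Taylor's theorem and Cauchy's estimates give $|F_\nu|\ll\delta^{7/4}$ at the nearest net point. The cell is then small, a contradiction.

If there is a zero $u_0\in\mathcal R$, map the interior of $\mathcal R'$ conformally to the unit disc, sending $u_0$ to $0$. Jensen's formula, with $|F_\nu'(u_0)|\ge\delta$ and $|F_\nu|\le\delta^{-1/4}$, bounds the number of zeros in $\mathcal R$ by $O(\log(1/\delta))$.

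(2) Subharmonicity and Parseval's identity give
$$\sum_\nu\sup_{\mathcal R'}\big(|F_\nu|^2+|Q_\nu|^2\big)\ll\sum_{j\ge0}e^{-j/(2D)}\ll D.$$
Together with (R2), this shows that there are $O(\delta^{1/2}D)$ bad cells.

Call a closed disc of radius $r$ centred on the unit circle *crowded* if it contains at least $20nr$ roots. This forces $r\le1/20$. Cell $\nu$ lies in the disc of radius $4/D$ about $e^{2\pi i\nu/D}$. If that disc is not crowded, the cell contains $O(n/D)$ roots. Such bad cells contribute $O(\delta^{1/2}n)$ roots in total.

For each remaining cell, take the largest concentric crowded disc with radius of the form $r=4\cdot3^j/D$. Divide $f$ by the linear factors of the roots in that disc, and apply the maximum principle on the disc of radius $5r$. On the crowded disc we obtain
$$|f|\le2^{-20nr}H(n+1)e^{5nr}\le1,$$
since $nr\ge0.4L$. The disc contains $\gg rD$ points $z_{\nu'}(1)$, and the corresponding cells are all small.

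By Vitali's lemma, choose disjoint discs among these whose triples cover them all. By (R2), their radii sum to $O(\delta^{1/2})$. The triples are not crowded, so they contain $O(\delta^{1/2}n)=O(n/\Gamma^6)$ roots. ∎

## 5. The prefix nearly determines every divisor

**Proposition 9.** Fix a prefix $P$ and an integer $d\in[n/\Gamma,n/2]$. Consider all pairs $(f,\Omega)$ in which $f$ is regular with prefix $P$ and $\Omega$ is a submultiset of its roots. These pairs can be divided into $e^{o(d)}$ classes, uniformly in $P$ and $d$, so that within each class
$$|s_k(\Omega)-s_k(\Omega')|<k/H\qquad(1\le k\le d).$$

*Proof.* Call a root *inner* if $\lambda(\alpha)\ge L/(10d)$, and *outer* otherwise. Every deep root is inner. An inner root that is not deep lies in a cell of some scale $D<20d/L$. Assign one such cell to it.

**Step 1: approximating inner roots.** For each inner root $\alpha$ we choose $\tilde\alpha$ with
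$$|\tilde\alpha^{-k}-\alpha^{-k}|\le n^{-1/30}\qquad(1\le k\le d).\tag{6}$$
The condition $|\tilde\alpha-\alpha|\le n^{-2}|\alpha|^{d+1}$ is sufficient for (6).

*Stable deep roots.* Here $|P(\alpha)|\le Hn|\alpha|^m$ and $|P'(\alpha)|\ge\frac12|\alpha|^{n/5}$. By (F3), $P$ has a root $\tilde\alpha$ within $2Hn^2|\alpha|^{m-n/5}$ of $\alpha$. This suffices because $m-n/5\ge d+n/20$ and $|\alpha|^n\le e^{-\Lambda}$. By (F2), there are $O(nL/\Lambda)$ deep roots.

*Roots in good cells.* Write $\alpha=z_\nu(u_0)$ and put $r=8\delta^{-5/4}|\alpha|^m\le n^{-1/10}$. On the circle $|u-u_0|=r$, Lemma 8 gives
$$|F_\nu(u)|\ge\delta r/2=4\delta^{-1/4}|\alpha|^m,\qquad|z_\nu(u)^mQ_\nu(u)|\le2\delta^{-1/4}|\alpha|^m.$$
By Rouché's theorem, $P$ has a root $\tilde\alpha=\alpha e^{-v/D}$ with $|v|<r$. The left side of (6) is then
$$\ll|\alpha|^{-d}nr/D\le n^{o(1)}|\alpha|^{m-d}\le n^{-1/20+o(1)}.$$
Summing Lemma 8(1) over the scales $D<20d/L$ shows that there are $O(d\log L/L)$ such roots.

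*Unstable roots and roots in bad cells.* Put $j(\alpha)=\lceil\max(\Lambda,n\lambda(\alpha))\rceil$, and let $\tilde\alpha$ be a nearest point of $e^{-j(\alpha)}\mathbb Z[i]$. The sufficient condition for (6) holds. By (R1) and Lemma 8(2),
$$\sum j(\alpha)\ll n\log L/\Gamma^2=o(d).$$

**Step 2: counting the approximations.** The first two kinds of roots in $\Omega$ give a multiset of $O(d\log L/L)$ roots of the fixed polynomial $P$. Since $d\ge n/\Gamma$, the number of such multisets is
$$\exp\big(O(d(\log L)^2/L)\big)=e^{o(d)}.$$
A point of the third kind can be specified, together with $j(\alpha)$, by a self-delimiting string of $O(j(\alpha))$ bits. Hence the vector
$$y_k=\sum_{\alpha\in\Omega\text{ inner}}\tilde\alpha^{-k}\qquad(1\le k\le d)$$
has only $e^{o(d)}$ possible values.

**Step 3: outer roots.** Let $u_k$ be the sum of $\alpha^{-k}$ over the outer roots in $\Omega$. For these roots $|\alpha|^{-k}\le n^{1/10}$ when $k\le d$. Summing geometric series gives
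$$\sum_{k\le d}|u_k|^2\ll n^{1/5}\sum_{\alpha,\alpha'}\min\big(n,|\arg(\alpha/\alpha')|^{-1}\big).$$
The Erdős–Turán theorem [ET] says that a sector of angle $\vartheta$ contains $n\vartheta/2\pi+O(\sqrt{nL})$ roots of $f$. Thus $O(n^{3/2}\sqrt L)$ pairs have angular distance at most $n^{-1/2}$. Each other pair contributes at most $\sqrt n$ to the double sum. Hence $\sum|u_k|^2\ll n^{2.7}\sqrt L$, and Cauchy–Schwarz gives $\sum|u_k|\ll n^{1.9}$. Together with (6), this yields
$$\sum_{k\le d}|s_k(\Omega)-y_k|\ll n^{2-1/30}.$$

**Step 4: rounding.** Let $t_k$ be a Gaussian integer nearest to $2H(s_k(\Omega)-y_k)/k$. A nearest lattice point to $x$ has modulus at most $2|x|$. So $\sum k|t_k|\ll n^{2-1/30}$.

For every $s>0$, the number of integer sequences $(b_k)$ with $\sum k|b_k|\le X$ is at most
$$e^{sX}\prod_{k\ge1}\frac{1+e^{-sk}}{1-e^{-sk}}\le e^{sX+C/s}.$$
Take $s=X^{-1/2}$ and treat real and imaginary parts separately. This leaves $\exp(O(n^{1-1/60}))=e^{o(d)}$ possibilities for $(t_k)$.

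Classify the pairs $(f,\Omega)$ by the two vectors $(y_k)$ and $(t_k)$. Within a class, the values of $s_k$ differ by at most $\sqrt2\,k/(2H)$. ∎

## 6. Proof of Theorem 2

Take $\Gamma=L^6$.

**Divisors of large degree.** Fix $d\in[n/\Gamma,n/2]$ and condition on $P$. Let $\Omega,\Omega'$ be the root multisets of rational divisors of degree $d$ of two regular polynomials with prefix $P$. By (F6), $g_\Omega$ and $g_{\Omega'}$ lie in $a_0^{-1}\mathbb Z[x]$. If they first differ in degree $k$, then $|s_k(\Omega)-s_k(\Omega')|\ge k/H$.

So each class of Proposition 9 contains at most one such divisor, up to scalars. Apply (F5) to the coefficients outside the prefix. This gives
$$\mathbb P(f\text{ is regular and has a divisor of degree }d)\le e^{o(d)}(1-\eta)^{d/3}\le e^{-cd}.\tag{7}$$

**Non-cyclotomic factors of small degree.** Here we follow [Kon, BV]. Let $g\in\mathbb Z[x]$ be primitive, irreducible and non-cyclotomic, with positive leading coefficient and $g(0)\ne0$. Suppose it has degree $d\le n/\Gamma$ and $M(g)\le M_0:=H\sqrt{n+1}$.

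We first count these polynomials. If two distinct ones $g_1,g_2$ of degree $d$ are congruent modulo $q$, then $q^d$ divides their nonzero resultant. Mahler's inequality [Mah] states that $|\operatorname{disc}h|\le N^NM(h)^{2N-2}$ for $h$ of degree $N$. It gives
$$q^{2d}\le|\operatorname{disc}(g_1g_2)|\le(2d)^{2d}M_0^{8d}.$$
So $g$ is determined by its reduction modulo any $q>2dM_0^4$. There are therefore $\exp(O(n/L^5))$ possible $g$.

Fix $g$ and a root $\alpha$. Let $e_s$ be the number of conjugates $\alpha'$ with $\alpha'^s=\alpha^s$. This number does not depend on the choice of $\alpha$. For coprime $s,s'$ we have $e_{ss'}\ge e_se_{s'}$, because an $ss'$-th root of unity factors uniquely into an $s$-th and an $s'$-th root of unity. Hence $e_p>1$ for at most $\log_2d$ primes $p$.

Choose a prime $p\in[CL^4,2CL^4]$ with $e_p=1$. The minimal polynomial of $\alpha^p$ then has Mahler measure $M(g)^p$. Dobrowolski's theorem [Dob] gives $\log M(g)\gg L^{-3}$, so $M(g)^p>2M_0$ if $C$ is large. Thus no nonzero integer polynomial of degree at most $n$ and height at most $2H$ vanishes at $\alpha^p$.

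Given the other coefficients, at most one assignment of $a_p,a_{2p},\dots$ therefore gives $g\mid f$. So $\mathbb P(g\mid f)\le\exp(-cn/L^4)$. A bound of the same form holds after summing over all $g$.

**Conclusion.** There are $O(n^2)$ cyclotomic polynomials of degree at most $n$. By (F5), the probability that one of degree greater than $n/2$ divides $f$ is at most $e^{-cn}$. Combine this with (5), (7) and the last paragraph. Outside an event of probability $\exp(-n/L^{320})$:

- $f$ has no divisor with degree in $[n/\Gamma,n/2]$;
- its irreducible factors of smaller degree are cyclotomic;
- its irreducible factors of larger degree are not cyclotomic.

The first condition shows that the irreducible factors cannot all have degree below $n/\Gamma$. So exactly one has degree above $n/2$. This proves the first assertion.

It remains to estimate the probability that a cyclotomic polynomial $\Phi_q$ divides $f$. For $q\le\sqrt n$, the sums $\sum_{i\equiv u\ (q)}a_i$, $0\le u<q$, are independent. By the Kolmogorov–Rogozin inequality, their atoms have size $O(\sqrt{q/n})$. If $\Phi_q\mid f$, the first $\varphi(q)$ sums are determined by the others. Hence
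$$\mathbb P(\Phi_q\mid f)\le(C\sqrt{q/n})^{\varphi(q)}.$$
This is $O(n^{-1/2})$ for $q=1,2$, and its sum over $3\le q\le\sqrt n$ is $O(1/n)$. For $q>\sqrt n$ we have $\varphi(q)\gg n^{1/4}$, so (F5) gives a negligible total. ∎

## 7. Proof of Theorem 3

We need an equidistribution lemma. Its proof uses a block argument similar to one in [BKK].

**Lemma 10.** Let $q$ be a product of distinct primes greater than $2H$, and suppose $\ell q^4\le n/L^2$. For each $p\mid q$, let $g_p\in\mathbb Z[x]$ be monic of degree at most $\ell$ with $p\nmid g_p(0)$. Then every value of the tuple $(f\bmod(p^2,g_p))_{p\mid q}$ has probability $1+O(n^{-10})$ times its probability under the uniform law.

*Proof.* Multiplying by powers of $x-1$, we may assume that each $g_p$ has degree $\ell$. The ring $\prod_p\mathbb Z[x]/(p^2,g_p)$ is free of rank $\ell$ over $\mathbb Z/q^2\mathbb Z$. Since $x$ is a unit, any $\ell$ consecutive powers of $x$ form a basis.

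Take $s=\lfloor(n-1)/\ell\rfloor$ disjoint blocks of $\ell$ consecutive indices in $[1,n-1]$. For an additive character $\chi$, let $N_b(\chi)$ count the indices $i$ in block $b$ with $\chi(x^i)\ne1$. By (F4) and the inequality of arithmetic and geometric means,
$$|\mathbb E\chi(f)|\le\prod_be^{-cN_b(\chi)/q^4}\le\frac1s\sum_be^{-csN_b(\chi)/q^4}.$$
Summing over all characters gives
$$\sum_\chi|\mathbb E\chi(f)|\le\big(1+q^2e^{-cs/q^4}\big)^\ell=1+O(n^{-10}).$$
The trivial character contributes $1$. Fourier inversion finishes the proof. ∎

Let $z=n^{1/20}$ and $T=\lceil L^2\rceil$. Consider primes $p_0<p\le z$, where $p_0>2H$ is a large constant. A bar denotes reduction modulo $p$.

**Step 1: repeated factors of large degree.** Fix $p$ and condition on all coefficients except $a_p,a_{2p},\dots,a_{Tp}$. This determines $\bar f'$. The probability that $\bar f'=0$ is at most $e^{-cn}$.

Otherwise $\bar f'$ has at most $n$ roots $\beta$ of degree greater than $T$ over $\mathbb F_p$. For each of them, $\beta^p$ has the same degree as $\beta$. So $\beta^p,\dots,\beta^{Tp}$ are linearly independent over $\mathbb F_p$. Since $p>2H$, at most one assignment of the free coefficients gives $\bar f(\beta)=0$.

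Thus, outside an event of probability at most
$$z\big(n(1-\eta)^T+e^{-cn}\big)=O(n^{-10}),\tag{8}$$
none of these reductions has a repeated irreducible factor of degree greater than $T$.

**Step 2: local events.** Call $r\in\{1,\dots,p-1\}$ *marked* if $(x-r)^2\mid\bar f$ and $p^2\nmid f(r)$. Let $R_r$ be the product of the following polynomials:

- all monic irreducibles $\pi\ne x-r$ with $\deg\pi\le T$ and $\pi^2\mid\bar f$;
- the factor $x-r$, if $(x-r)^3\mid\bar f$.

Let $\mathcal E_p$ be the event that some marked $r$ has $R_r=1$. Such an $r$ is unique.

Below, $g$ ranges over monic squarefree polynomials over $\mathbb F_p$ with $g(0)\ne0$ whose irreducible factors have degree at most $T$. Let $I(r,g)$ be the indicator that $r$ is marked and $g\mid R_r$. With $\mu$ the Möbius function, put
$$X_p=\sum_r\sum_{\deg g\le T}\mu(g)I(r,g),\qquad Y_p=\sum_r\sum_{T<\deg g\le2T}I(r,g).$$
Then $|\mathbf 1_{\mathcal E_p}-X_p|\le Y_p$. Indeed, if $R_r\ne1$, fix an irreducible $\pi\mid R_r$ and pair the divisors $g$ and $g\pi$ of $R_r$. They cancel in $X_p$, or are both absent, unless $\deg g\le T<\deg(g\pi)\le2T$.

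The indicator $I(r,g)$ depends only on $f$ modulo $p^2$ and $(x-r)^3g^2$, for any monic lift of $g$. Under the uniform law its mean is $p^{-2}(1-1/p)\varrho(g)$. Here $\varrho$ is multiplicative, with $\varrho(x-r)=1/p$ and $\varrho(\pi)=p^{-2\deg\pi}$ for the other irreducibles.

Since $\sum_{g\ne1}\varrho(g)=O(1/p)$, the uniform mean of $X_p$ is
$$\omega_p=1/p+O(1/p^2).$$
The uniform means of the absolute values of its terms sum to at most $1$. The uniform mean of $Y_p$ is $O(p^{-T})$.

Let $q\le z^2$ be a product of distinct primes in our range. We have
$$\Big|\prod_{p\mid q}\mathbf 1_{\mathcal E_p}-\prod_{p\mid q}X_p\Big|\le\prod_{p\mid q}(1+Y_p)-1.$$
Expand the products and apply Lemma 10 term by term, with $\ell=4T+3$. This yields
$$\mathbb P\Big(\bigcap_{p\mid q}\mathcal E_p\Big)=\prod_{p\mid q}\omega_p+O(n^{-10}).$$

**Step 3: the sieve.** Selberg's upper bound sieve now gives
$$\mathbb P(\text{no }\mathcal E_p\text{ occurs})\le\Big(\sum_{q\le z}\prod_{p\mid q}\frac{\omega_p}{1-\omega_p}\Big)^{-1}+O(z^2n^{-10})\ll\frac1L.$$
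The sum is over squarefree $q$ whose prime factors exceed $p_0$.

Suppose that $\mathcal E_p$ occurs and the exceptional event in (8) does not. Then $\bar f$ has degree $n$, one double root $r$, and no other multiple root. By Hensel's lemma, $f=f_1f_2$ over $\mathbb Z_p$, where $f_1$ is monic, $\bar f_1=(x-r)^2$, and $\bar f_2$ is squarefree and coprime to $\bar f_1$.

Since $p^2\nmid f(r)$, the quadratic $f_1(x+r)$ is Eisenstein. As $p$ is odd, $v_p(\operatorname{disc}f)=v_p(\operatorname{disc}f_1)=1$. Inertia at $p$ exchanges the roots of $f_1$ and fixes those of $f_2$, so it supplies a transposition. ∎

## 8. Proof of Theorem 1

A primitive subgroup of $S_n$ that contains a transposition equals $S_n$. By Theorems 2 and 3, it suffices to show that the following event has probability $O(1/L)$:

> $f$ is irreducible, and its root field $K=\mathbb Q(\alpha)$ has a subfield $K_0$ with $k=[K_0:\mathbb Q]\ge2$ and $d=[K:K_0]\ge2$.

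Take $\Gamma=L^{30}$. We treat three cases, using $kd=n$.

**Case 1: $k<\Gamma$.** The field $K$ has an order of discriminant $\operatorname{disc}f$, also when $f$ is not monic [BM]. The discriminant tower formula and Mahler's inequality give
$$|\operatorname{disc}K_0|\le|\operatorname{disc}f|^{1/d}\le n^{O(k)}.$$
By Minkowski's theorem, as in the usual proof of Hermite's finiteness theorem, $K_0$ is generated by an algebraic integer whose conjugates have modulus at most $C^k|\operatorname{disc}K_0|^{1/2}$. Counting minimal polynomials leaves $\exp(L^{O(1)})$ possible fields $K_0$.

Fix $K_0$, its embeddings $\iota_1,\dots,\iota_k$ into $\mathbb C$, and the prefix $P$. Suppose that $f$ is regular. Let $g\in K_0[x]$ be the minimal polynomial of $\alpha$ over $K_0$, normalized by $g(0)=1$. It has degree $d\in[n/\Gamma,n/2]$, and $f=a_0\prod_j\iota_j(g)$. By (F6), $a_0g$ has integral coefficients.

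The classes in Proposition 9 of the root sets of $\iota_1(g),\dots,\iota_k(g)$ determine $g$. To see this, suppose two such polynomials first differ in degree $s$. The difference of those coefficients is a nonzero element of $a_0^{-1}\mathcal O_{K_0}$. Under some $\iota_j$ it has modulus at least $1/H$. By (F6), the corresponding $s$-th power sums differ by at least $s/H$, so the classes differ.

Thus at most $\exp(L^{O(1)})(e^{o(d)})^k=e^{o(n)}$ regular polynomials with prefix $P$ fall under Case 1. Each has conditional probability at most $(1-\eta)^{n-m}$. Together with (5), this shows that Case 1 has negligible probability.

For the remaining cases we use a second moment argument. Given a set of primes $p>2H$ and a set of degrees greater than $1$, let $X$ count the pairs $(p,\pi)$ in which $\pi\in\mathbb F_p[x]$ is monic, irreducible, of one of those degrees, and divides $\bar f$. In both applications below, Lemma 10 makes these divisibility events pairwise independent up to a factor $1+O(n^{-10})$. Hence
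$$\mathbb P(X=0)\ll1/\mathbb EX+n^{-10}.\tag{9}$$
Each prime $p$ and degree $\ell$ contribute $\asymp1/\ell$ to $\mathbb EX$.

Suppose $\pi$ is a simple factor of $\bar f$ of prime degree $\ell$. Hensel's lemma gives a prime $\mathfrak P$ of $K$, lying above a prime $\mathfrak p$ of $K_0$, with
$$\ell=[K_{\mathfrak P}:\mathbb Q_p]=[K_{\mathfrak P}:(K_0)_{\mathfrak p}]\,[(K_0)_{\mathfrak p}:\mathbb Q_p].\tag{10}$$
The two factors on the right are at most $d$ and $k$, respectively.

**Case 2: $k,d\ge\Gamma$.** Use the primes $2H<p\le L^3$ and the prime degrees $\ell\in(n/\Gamma,2n/\Gamma]$. Lemma 10 applies because $(4n/\Gamma)L^{24}\le n/L^2$. We have $\mathbb EX\gg L^2/\log L$. By the same lemma, the probability that $\pi^2\mid\bar f$ for one of these pairs is $\ll\sum_{p,\ell}p^{-\ell}$, which is negligible.

So, with probability $1-O(1/L)$, there is a simple factor of prime degree $\ell>n/\Gamma$. Then (10) forces $\max(k,d)>n/\Gamma$, which excludes Case 2.

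**Case 3: $d<\Gamma$.** Fix a prime degree $\ell\in[\Gamma,2\Gamma]$, and use the first $\lceil\ell L\rceil$ primes above $2H$. Then $\mathbb EX\asymp L$.

Let $Y$ count the triples $(p,\pi,\varpi)$ with $\pi\varpi\mid\bar f$. Here $\pi$ is monic and irreducible of degree $\ell$, and $\varpi$ is a power of a monic irreducible, with $\deg\varpi=j\ell$ for some $1\le j\le\Gamma$. There are $O(p^t/t)$ such powers of degree $t$, and powers of $x$ cannot divide $\bar f$. Lemma 10 gives
$$\mathbb EY\ll\ell L\cdot\frac1\ell\sum_{j\le\Gamma}\frac1{j\ell}\ll\frac1L.$$
By (9), with probability $1-O(1/L)$ we have $X>0$ and $Y=0$.

On this event take a pair $(p,\pi)$ counted by $X$. The factor $\pi$ is simple because $Y=0$. Since $\ell>d$, equation (10) shows that $K_{\mathfrak P}=(K_0)_{\mathfrak p}$, of degree $\ell$ over $\mathbb Q_p$.

As $d\ge2$, another prime of $K$ lies above $\mathfrak p$. Its local degree over $\mathbb Q_p$ is $j\ell$ with $1\le j<d$. It corresponds to another irreducible factor of $f$ over $\mathbb Q_p$. By Hensel's lemma, the reduction of that factor is a power $\varpi$ of an irreducible polynomial. Then $\pi\varpi\mid\bar f$, contradicting $Y=0$.

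This excludes Case 3 and completes the proof of Theorem 1. ∎
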